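\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Infinite Sasaki bouquets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least five, we construct closed contact manifolds
with infinitely many inequivalent toric Sasakian structures. Hence Sasaki
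bouquets can be infinite. In dimension five, we give an example in which all
of these structures have constant scalar curvature. We also show that the
contact link of an isolated singularity does not bound its multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the Sasakian structures on one
closed contact manifold can have infinitely many different types of symmetry.
A Sasakian structure on $(Y,\xi)$ determines a conjugacy class of tori in the
contactomorphism group $\Cont(Y,\xi)$, namely that of a maximal torus of its
automorphism group. The Reeb vector fields in the Lie algebra of this torus
form its \emph{Sasaki cone}. Boyer \cite{Bo13} calls the collection of these
cones, one for each conjugacy class that occurs, the \emph{Sasaki bouquet} of
$(Y,\xi)$. A basic problem of the theory is whether bouquets are always
finite; see \cite{Bo13,BHLT}. We show that they are not, even if one counts
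only tori of the largest possible dimension.

Here is a typical example. Blow up two opposite torus fixed points of
$\bP^1\times\bP^1$, and let $B_k$ be the orbifold obtained by giving the
exceptional curves $E,E'$ a stabilizer $\mu_k$. The circle bundle over $B_k$
with class $c_1(\mathcal O(2,3))-\frac1k(E+E')$ is a toric Sasakian manifold
$Y_k$. Its Reeb flow remembers $k$. Its contact structure does not: all $Y_k$
with $k$ large are contactomorphic.

\subsection{The main theorem}
Contact manifolds are connected and cooriented, and contactomorphisms preserve
the coorientation. The \emph{Chern number} of $(Y,\xi)$ is the nonnegative
generator of $\langle c_1(\xi),\pi_2(Y)\rangle\subset\bZ$.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}[(1)]
\item\label{main1} Let $n\ge2$, $b\ge2$ and $N\ge1$ be integers. There is a
closed, simply connected contact manifold $(Y,\xi)$ of dimension $2n+1$, with
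$H_2(Y,\bZ)\cong\bZ^b$ and Chern number $N$, such that $\Cont(Y,\xi)$ contains
infinitely many tori of dimension $n+1$ with the following properties. Each
preserves a Sasakian structure with contact distribution $\xi$, and no two are
conjugate, even by a homeomorphism of $Y$.
\item\label{main2} There is a closed, simply connected contact $5$-manifold
which carries, for every large integer $k$, a compatible toric Sasakian
structure of constant scalar curvature whose Reeb flow is a circle action with
largest stabilizer $\mu_k$. The corresponding $3$-tori lie in infinitely many
conjugacy classes.
\end{enumerate}
\end{theorem}

A torus in $\Cont(Y,\xi)$ acts effectively and in a Hamiltonian way on the
symplectization, so it has dimension at most $n+1$. The tori in the theorem
are therefore maximal.

\subsection{Special cases and the strategy of proof}

We first place the theorem among earlier results and discuss its hypotheses.

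\begin{remark}[Earlier work]
Lerman found infinitely many non-conjugate tori for overtwisted contact
structures on lens spaces \cite{Le01}; such structures are not Sasakian. He
also found arbitrarily large finite numbers of non-conjugate tori on circle
bundles over Hirzebruch surfaces \cite{Le03b}. Further finite bouquets were
constructed by Boyer \cite{Bo13} and Boyer--Pati \cite{BP14}. These
constructions lift several torus actions from one symplectic quotient. A closed
symplectic manifold has only finitely many toric structures, by a theorem of
McDuff and Borisov \cite{McD11}. Part~\eqref{main1} shows that the contact
analogue of their theorem is false.

Legendre \cite{Leg11} showed that a toric contact $5$-manifold can carry more
than one ray of Sasakian metrics of constant scalar curvature. In
part~\eqref{main2}, one contact structure carries infinitely many pairwise
non-isomorphic rays.
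\end{remark}

\begin{example}[Case of dimension five]
By the Smale--Barden classification \cite{Ba65}, the manifolds of
part~\eqref{main1} with $n=2$ are $\#_b(S^2\times S^3)$ for $N$ even and
$(S^2\mathbin{\tilde\times}S^3)\,\#\,\#_{b-1}(S^2\times S^3)$ for $N$ odd.
Thus every closed, simply connected $5$-manifold whose second homology is free
of rank at least two has a contact structure with an infinite bouquet.
\end{example}

\begin{remark}[The hypotheses]
Some condition on $c_1$ is needed in the toric case. If $c_1(\xi)=0$, a toric
Sasakian structure is described by a lattice polytope. Abreu and Macarini
\cite{AM20} express its volume through the mean Euler characteristic, an
invariant of the contact structure, and there are only finitely many lattice
polytopes of a given volume up to equivalence \cite{LZ91}. We do not use this
fact. We make no claim about $b=1$, or about non-toric structures with $c_1=0$.
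\end{remark}

\begin{remark}[Strategy of proof]
We blow up a closed Reeb orbit $\gamma$ of a toric contact manifold. The
blow-up depends on positive weights $p=(p_1,\dots,p_n)$. Near $\gamma$, a
change of weights can be undone by an automorphism of the torus, at the cost of
twisting the framing of $\gamma$. This twist does not extend equivariantly,
which is why the torus actions differ. If $c_1\neq0$, however, a suitable
twist does extend as a contactomorphism. It is obtained by sweeping $\gamma$
across a sphere with nonzero Chern number.
\end{remark}

\subsection{A twisting theorem for transverse knots}

The last step holds without any symmetry. Put $S^1=\bR/\bZ$, write
$z_j=|z_j|e^{2\pi i\theta_j}$, and give $S^1\times\bC^n$ the contact form
\[
\alpha_0=d\theta+\sum_{j=1}^n\pi|z_j|^2\,d\theta_j .
\]
A \emph{framed knot} in a contact manifold is a circle $\gamma$ together with
a contactomorphism from a neighborhood of $\gamma$ to a neighborhood of
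$S^1\times\{0\}$, taking $\gamma$ to $S^1\times\{0\}$. For $m\in\bZ^n$, set
$|m|=m_1+\dots+m_n$ and define near $\gamma$ the \emph{twist}
\begin{equation}\label{eq:twist}
\tau_m(\theta,z)=\Bigl(\theta,\frac{e^{-2\pi im_1\theta}z_1}{\sqrt h},\dots,
\frac{e^{-2\pi im_n\theta}z_n}{\sqrt h}\Bigr),
\qquad h=1+\sum_jm_j\pi|z_j|^2 .
\end{equation}
One has $\tau_m^*\alpha_0=\alpha_0/h$. For equal $m_j$, this is the squeezing
map used by Eliashberg--Kim--Polterovich \cite{EKP06}. The blow-up of a framed
knot with weights $p$ is recalled in \S\ref{ss:blowup}.

\begin{theorem}\label{thm:twist}
Let $(Y,\xi)$ be a contact manifold of dimension $2n+1\ge5$ with Chern number
$N$. Let $\gamma^1,\dots,\gamma^r$ be disjoint framed knots, and let
$m^1,\dots,m^r\in\bZ^n$ satisfy $|m^a|\in N\bZ$ for all $a$.
\begin{enumerate}[(1)]
\item\label{twist1} There is a compactly supported contactomorphism of $Y$
which equals $\tau_{m^a}$ near $\gamma^a$ for every $a$.
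\item\label{twist2} There is a constant $p_0$ with the following property. If
all entries of $p^1,\dots,p^r\in\bZ^n$ are at least $p_0$, then the blow-up of
these knots with weights $p^1,\dots,p^r$ is contactomorphic to the blow-up with
weights $p^1+m^1,\dots,p^r+m^r$.
\end{enumerate}
\end{theorem}

\section{Examples and an application to singularities}

Toric Sasakian manifolds are described by polyhedral cones, as recalled in
\S\ref{ss:cones}. In this section we write down the cones of two families and
state a consequence for links of singularities.

\subsection{Examples}

\subsubsection{Pentagons}
Consider the cone in $\bR^3$ with inward normals
\[
(1,0,0),\quad(p_1,p_2,-1),\quad(0,1,0),\quad(-2,1,1),\quad(0,0,1).
\]
It is a blow-up of the cone obtained by omitting the second normal, which has
Chern number $1$. By Theorem~\ref{thm:twist} with $m=(1,0)$ and $m=(0,1)$, all
large $p_1,p_2$ give the same contact manifold. This is the case $n=b=2$,
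$N=1$ of Theorem~\ref{thm:main}\eqref{main1}.

\subsubsection{Hexagons}\label{ss:hexagons}
For an integer $k\ge2$, let
\[
P_k=\bigl\{(x,y)\in[0,2]\times[0,3]\ :\ \tfrac1k\le x+y\le5-\tfrac1k\bigr\}.
\]
The cone over $P_k\times\{1\}$ has inward normals
\begin{gather*}
v_1=(1,0,0),\quad v_2=(0,1,0),\quad v_3=(-1,0,2),\quad v_4=(0,-1,3),\\
u=kv_1+kv_2-v_0,\qquad u'=kv_3+kv_4-v_0,
\end{gather*}
where $v_0=(0,0,1)$. It defines the manifold $Y_k$ of the introduction, and
$v_0$ generates the Reeb circle with quotient $B_k$. These are the manifolds of
Theorem~\ref{thm:main}\eqref{main2}.

\subsection{Links of isolated singularities}

The link of an isolated complex singularity has a canonical contact structure,
which retains algebraic information. For instance, McLean \cite{McL16} proved
that it detects smoothness of normal threefold singularities. The next result,
proved in \S\ref{ss:proof1}, limits what it can detect.

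\begin{corollary}\label{cor:sing}
In every complex dimension at least three, there is a sequence of isolated
normal toric singularities whose links are all contactomorphic, and whose
embedding dimensions and multiplicities tend to infinity.
\end{corollary}

\section{Toric contact manifolds and contact blow-ups}

\subsection{Good cones}\label{ss:cones}
We follow \cite{Le03a}. Let $n\ge2$ and $T=\bR^{n+1}/\bZ^{n+1}$. Let
\[
C=\{x\in(\bR^{n+1})^*:\langle x,v_i\rangle\ge0,\ i=1,\dots,d\}
\]
be a strictly convex cone with nonempty interior and $d$ facets, with primitive
inward normals $v_i\in\bZ^{n+1}$. It is \emph{good} if every extremal ray lies
on exactly $n$ facets, and the normals of these facets extend to a basis of
$\bZ^{n+1}$.

A good cone determines a closed contact $T$-manifold $Y_C$ of dimension $2n+1$.
It is the unique one with moment cone $C$. Its symplectization is obtained from
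$(C\setminus0)\times T$, with Liouville form $\langle x,d\theta\rangle$, by
collapsing the circle generated by $v_i$ over the $i$th facet. We use the
following standard facts.
\begin{enumerate}[(a)]
\item\label{fact:sasaki} The manifold $Y_C$ has a compatible $T$-invariant
Sasakian structure \cite{BG00}. It is the link of the affine toric variety
$\Spec\bC[C\cap(\bZ^{n+1})^*]$, which is smooth away from its fixed point
\cite{MSY06}.
\item\label{fact:stab} The one-dimensional stabilizers of points of $Y_C$ are
exactly the circles generated by the $v_i$.
\item\label{fact:top} One has $\pi_1(Y_C)=\bZ^{n+1}/\sum_i\bZ v_i$ and
$\pi_2(Y_C)=\{a\in\bZ^d:\sum_ia_iv_i=0\}$. Up to an overall sign, $c_1(\xi)$
takes the value $\sum_ia_i$ on $a$. See \cite{Le04,AM12}.
\end{enumerate}
Write $N(C)$ for the Chern number of $Y_C$, and set
\[
D(C)=\max_{i_0,\dots,i_n}|\det(v_{i_0},\dots,v_{i_n})| .
\]

\begin{lemma}\label{lem:det}
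If a homeomorphism $Y_C\to Y_{C'}$ conjugates one torus onto the other, then
$D(C)=D(C')$.
\end{lemma}

\begin{proof}
The homeomorphism is equivariant for a continuous automorphism of $T$, which is
given by an element of $\mathrm{GL}_{n+1}(\bZ)$. By \eqref{fact:stab}, this
element takes the set $\{\pm v_i\}$ to the corresponding set for $C'$.
\end{proof}

\subsection{Blowing up a framed knot}\label{ss:blowup}
The following construction is an instance of Lerman's contact cut \cite{Le01}.
Contact blow-ups were proposed by Gromov \cite{Gr86}. Blow-ups of transverse
loops, and their dependence on choices, were studied by
Casals--Pancholi--Presas \cite{CPP15}.

On the symplectization of $S^1\times\bC^n$, with Liouville form
$\lambda=x_0\alpha_0$ and $x_0>0$, put $w=\sqrt{x_0}\,z$ and $x_j=\pi|w_j|^2$.
Then
\begin{equation}\label{eq:model}
\lambda=x_0\,d\theta+\sum_{j=1}^nx_j\,d\theta_j .
\end{equation}
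For $p\in\bZ_{>0}^n$, the homogeneous Hamiltonian
\[
H_p=p_1x_1+\dots+p_nx_n-x_0
\]
generates the free circle action
$(x_0,\theta,w_j)\mapsto(x_0,\theta-t,e^{2\pi ip_jt}w_j)$. The set $\{H_p\le0\}$
lies over the compact neighborhood
\[
E_p=\Bigl\{\sum_jp_j\pi|z_j|^2\le1\Bigr\}
\]
of $S^1\times\{0\}$, which shrinks to this circle as $\min_jp_j\to\infty$.

Let $\gamma\subset Y$ be a framed knot, and suppose that $E_p$ lies in its
chosen neighborhood. In the symplectization of $Y$, remove $\{H_p<0\}$ and
collapse the circle orbits in $\{H_p=0\}$. Near the collapsed locus, the smooth
structure and the Liouville form are those of the reduction
\[
\{(q,\zeta):H_p(q)=\pi|\zeta|^2\}/S^1,\qquad\zeta\in\bC,
\]
where the circle acts on $\zeta$ with weight $-1$. The result is the
symplectization of a contact manifold $Y_p$, the \emph{blow-up with weights
$p$}. The construction uses only the complement of the interior of $E_p$ and
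the germ of $H_p$ along its zero set. Disjoint knots can be blown up
simultaneously once the weights are large.

\subsection{Blowing up a toric orbit}
Let $C$ be a good cone and $\rho$ an extremal ray. Number the normals so that
$v_1,\dots,v_n$ vanish on $\rho$. Complete them to a basis by a vector $v_0$
which is positive on $\rho$, and put $x_j=\langle x,v_j\rangle$ for
$0\le j\le n$. Near $\rho$, the symplectization of $Y_C$ is then the model
\eqref{eq:model}. Thus the circle orbit corresponding to $\rho$ is a framed
knot. The function $H_p$ is the component of the moment map in the direction
\[
u_p=p_1v_1+\dots+p_nv_n-v_0 .
\]

\begin{lemma}\label{lem:toric}
Let $C_p=C\cap\{H_p\ge0\}$. If $\min_jp_j$ is large, the following hold.
\begin{enumerate}[(1)]
\item\label{toric1} The cone $C_p$ is good, its normals are
$v_1,\dots,v_d,u_p$, and they generate $\bZ^{n+1}$. The blow-up of $Y_C$ with
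weights $p$ is $Y_{C_p}$.
\item\label{toric2} $D(C_p)\to\infty$ as $p_1\to\infty$.
\item\label{toric3} Suppose that the normals of $C$ generate $\bZ^{n+1}$ and
that $N(C)=N>0$. There is a residue class modulo $N$ such that $N(C_p)=N$
whenever $|p|$ lies in it.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $x_1+\dots+x_n$ is positive on $C\setminus\rho$. Hence, for large
weights, $C\cap\{H_p\le0\}$ lies in a small conical neighborhood of $\rho$. All
the old facets survive, and $\rho$ is replaced by $n$ rays. The $j$th of these
lies on the facets with normals $u_p$ and $v_i$, $1\le i\le n$, $i\ne j$. Since
$u_p,v_1,\dots,v_n$ is a basis of $\bZ^{n+1}$, the cone is good and its normals
generate. The blow-up inherits the $T$-action and has moment cone $C_p$. This
proves \eqref{toric1}.

The normal $v_{n+1}$ does not vanish on $\rho$, so
$\det(v_1,\dots,v_{n+1})\ne0$. Now \eqref{toric2} follows from
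\[
\det(u_p,v_2,\dots,v_{n+1})
=p_1\det(v_1,\dots,v_{n+1})-\det(v_0,v_2,\dots,v_{n+1}).
\]

For \eqref{toric3} we use \S\ref{ss:cones}\eqref{fact:top}. Every relation
among the normals of $C$ is one among the normals of $C_p$, so $N(C_p)$ divides
$N$. The hypotheses give a homomorphism $\ell\co\bZ^{n+1}\to\bZ/N$ with
$\ell(v_i)=1$ for $1\le i\le d$. If $|p|\equiv1+\ell(v_0)$, then
$\ell(u_p)=1$ as well. Applying $\ell$ to a relation among the normals of $C_p$
shows that the sum of its coefficients is divisible by $N$. Hence $N(C_p)=N$.
\end{proof}

\section{Twists and the local case}

In this section we treat contactomorphisms defined near a framed knot $\gamma$.
We show that twists change the weights of a blow-up, and that a germ which
preserves the homotopy class of the framing extends to all of $Y$.

\subsection{Twists and weights}

\begin{lemma}\label{lem:weights}
Let $\psi$ be a contactomorphism of $Y$ which equals $\tau_m$ near $\gamma$.
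There is a constant $p_0$ such that $\psi$ induces a contactomorphism
$Y_p\to Y_{p+m}$ whenever $\min_jp_j\ge p_0$. The same holds for several
disjoint knots.
\end{lemma}

\begin{proof}
The lift of $\tau_m$ to the symplectization which preserves $\lambda$ is
\[
\hat\tau_m(x_0,\theta,w_j)
=\Bigl(x_0+\sum_im_ix_i,\ \theta,\ e^{-2\pi im_j\theta}w_j\Bigr).
\]
Its inverse is $\hat\tau_{-m}$, and
\[
H_{p+m}\circ\hat\tau_m=H_p .
\]
Choose $p_0$ so that, for $\min_jp_j\ge p_0$, we have $\psi=\tau_m$ near $E_p$
and $\psi^{-1}=\tau_{-m}$ near $E_{p+m}$. Then $\psi(E_p)=E_{p+m}$, and the
lift of $\psi$ identifies $H_p$ with $H_{p+m}$ near their zero sets. It
therefore identifies the two circle actions and the two reductions, compatibly
with the Liouville forms. The argument applies near each knot separately.
\end{proof}

\subsection{Germs of degree zero}
Let $g$ be a contactomorphism defined near $\gamma$ which fixes $\gamma$
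pointwise. Along $\gamma$ we have $\xi=\bC^n$, and $dg|_\xi$ is a loop in the
conformal symplectic group $\bR_{>0}\times\mathrm{Sp}(2n,\bR)$. This group
retracts onto $\mathrm U(n)$, so the loop has a \emph{degree} $\deg g\in\bZ$.
The degree is additive under composition, and $\deg\tau_m=-|m|$.

\begin{lemma}\label{lem:germ}
If $\deg g=0$, then some compactly supported contactomorphism of $Y$ equals $g$
near $\gamma$.
\end{lemma}

\begin{proof}
This is the usual argument with Gray stability. Let $A(\theta)$ be the loop
$dg|_\xi$. A homotopy from the constant loop to $A$ gives a path of germs of
diffeomorphisms from the identity to $(\theta,z)\mapsto(\theta,A(\theta)z)$.
The last map has the same $1$-jet as $g$ along $\gamma$, so we can continue the
path to $g$ by linear interpolation. We obtain a smooth path of germs $g_t$
with $g_0=\id$ and $g_1=g$. Each $g_t$ fixes $\gamma$ pointwise and acts on
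$\xi|_\gamma$ by conformally symplectic maps.

Put $\alpha_{t,s}=(1-s)\alpha_0+s\,g_t^*\alpha_0$ for $0\le s\le1$. At points
of $\gamma$ we have $\alpha_{t,s}=\alpha_0$, and $d\alpha_{t,s}|_\xi$ is a
positive multiple of $d\alpha_0|_\xi$. Hence all $\alpha_{t,s}$ are contact
forms near $\gamma$. Define $V_{t,s}\in\ker\alpha_{t,s}$ by
\[
\iota_{V_{t,s}}d\alpha_{t,s}=-\partial_s\alpha_{t,s}
\quad\text{on }\ker\alpha_{t,s}.
\]
This vector field vanishes on $\gamma$, so its flow from $s=0$ to $s=1$ is
defined near $\gamma$. The resulting germ $h_t$ takes $\ker\alpha_0$ to
$\ker g_t^*\alpha_0$. For $t=0,1$, the form $g_t^*\alpha_0$ is a multiple of
$\alpha_0$, so $V_{t,s}=0$ and $h_t=\id$.

Thus $g_t\circ h_t$ is a path of contact germs from $\id$ to $g$, all fixing
$\gamma$. Multiply its contact Hamiltonian by a cutoff function equal to $1$
near $\gamma$. The time-one map of the resulting flow is the required
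extension.
\end{proof}

\section{Sweeping a knot across a sphere}

We now prove Theorem~\ref{thm:twist}, and deduce Theorem~\ref{thm:main} and
Corollary~\ref{cor:sing}.

\subsection{Loops of transverse knots}
The next lemma is a case of Gromov's $h$-principle for maps transverse to a
contact structure \cite{Gr86}. We include a direct proof.

\begin{lemma}\label{lem:loop}
Let $(Y,\xi)$ have dimension at least five, let $\gamma\co S^1\to Y$ be a framed
knot, and let $A\in H_2(Y,\bZ)$ be a spherical class. There is a smooth family
of embeddings $\gamma_t\co S^1\to Y$, $t\in[0,1]$, transverse to $\xi$ and equal
to $\gamma$ for $t$ near $0$ and $1$, which sweeps out a torus of class $A$.
\end{lemma}

\begin{proof}
Fix a contact form $\alpha$ and a complex structure $J$ on $\xi$ compatible with
$d\alpha$. Take the connected sum of the map $(t,s)\mapsto\gamma(s)$ with a
sphere of class $A$. This gives a smooth map $f\co S^1\times S^1\to Y$ of class
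$A$, with $f(t,\cdot)=\gamma$ for $t\notin[\frac13,\frac23]$. The bundle
$f^*\xi$ has real rank at least four, so it has a section $X$ with
$d\alpha(X,JX)=1$.

Using an exponential map, choose a smooth family of maps $\Psi_y\co\xi_y\to Y$,
defined near $0$, with $\Psi_y(0)=y$ and with derivative the inclusion. The
form $\Psi_y^*\alpha$ vanishes at $0$. Its linear part is
$\frac12\iota_vd\alpha_y+dQ_y$, where $v\in\xi_y$ is the position vector and
$Q_y$ is a quadratic form. Follow $\Psi_y(v)$ by the Reeb flow for time
$-Q_y(v)$. This subtracts $dQ_y$ from the pullback, so we may assume that
\[
\Psi_y^*\alpha=\tfrac12\iota_vd\alpha_y+O(|v|^2).
\]

Let $a\co[0,1]\to[0,1]$ be smooth, equal to $1$ on $[\frac13,\frac23]$ and to
$0$ near the endpoints. For $\epsilon>0$ and a positive integer $\nu$, set
\[
\gamma_t(s)=\Psi_{f(t,s)}\bigl(\epsilon\,a(t)\,e^{2\pi\nu sJ}X(t,s)\bigr).
\]
Uniformly in $t$ and $s$, we have
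\[
\alpha(\partial_s\gamma_t)
=\alpha(\partial_sf)+\pi\nu\epsilon^2a(t)^2+O(\epsilon)+O(\nu\epsilon^3).
\]
Fix $K>\max|\alpha(\partial_sf)|$, put $\epsilon=\sqrt{K/\pi\nu}$, and let
$\nu\to\infty$. The error terms tend to zero. The main term
$\alpha(\partial_sf)+Ka^2$ is positive everywhere: for $t\in[\frac13,\frac23]$
by the choice of $K$, and for other $t$ because $\alpha(\partial_s\gamma)>0$.
So for large $\nu$, every $\gamma_t$ is an immersion transverse to $\xi$.

Finally, a double point $\gamma_t(s)=\gamma_t(s')$ imposes at least five
conditions on three parameters. A generic $C^1$-small perturbation, fixed for
$t$ near $0$ and $1$, therefore makes all $\gamma_t$ embeddings. It preserves
transversality, and the resulting torus is homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Suppose first that $r=1$, and write $\gamma=\gamma^1$ and $m=m^1$. Choose a
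spherical class $A$ with $\langle c_1(\xi),A\rangle=|m|$, and let $\gamma_t$ be
as in Lemma~\ref{lem:loop}.

This family extends to a contact isotopy. Indeed, put $W_t=\partial_t\gamma_t$.
A contact Hamiltonian $G_t$ has vector field $W_t$ along $\gamma_t$ exactly
when
\[
G_t=\alpha(W_t)\quad\text{and}\quad dG_t|_\xi=-\iota_{W_t}d\alpha|_\xi
\qquad\text{along }\gamma_t .
\]
As $\xi$ is complementary to the tangent line of the embedded curve $\gamma_t$,
these conditions can be met by a smooth family of compactly supported
functions. Their flow $\varphi_t$ satisfies $\varphi_t\circ\gamma=\gamma_t$. In
particular, $\varphi_1$ fixes $\gamma$ pointwise.

The maps $d\varphi_t$ trivialize the pullback of $\xi$ to the cylinder
$[0,1]\times S^1$. Its pullback to the torus is recovered from the clutching
function $d\varphi_1|_\xi$. Hence
$\deg\varphi_1=\pm\langle c_1(\xi),A\rangle$. Let $\varphi$ be whichever of
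$\varphi_1^{\pm1}$ has degree $-|m|$. Then the germ $\varphi^{-1}\circ\tau_m$
has degree zero. By Lemma~\ref{lem:germ}, it extends to a compactly supported
contactomorphism $g$. The composition $\varphi\circ g$ equals $\tau_m$ near
$\gamma$.

For general $r$, apply this to $\gamma^a$ in the complement of the other knots.
That complement is connected and has Chern number $N$, since paths and spheres
can be moved off the knots. We get a contactomorphism of $Y$ which is
$\tau_{m^a}$ near $\gamma^a$ and the identity near the other knots. The
composition of these $r$ maps proves \eqref{twist1}. Part~\eqref{twist2} follows
from Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Infinitely many tori}\label{ss:proof1}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{main1}]
Let $e_0,\dots,e_n$ be the standard basis of $\bZ^{n+1}$, and put $q=n-1+N$.
Start with the cone whose normals are
\[
e_0,\dots,e_n\quad\text{and}\quad e=e_1+\dots+e_n-qe_0 .
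\]
Its extremal rays are spanned by $e_j^*$ and $e_0^*+qe_j^*$ for $1\le j\le n$.
The normals vanishing on these two rays are the $e_i$ with $i\ne0,j$, together
with $e_0$ and $e$ respectively. Both sets extend to bases, so the cone is good.
The relations among its normals are generated by $e+qe_0-e_1-\dots-e_n=0$. Its
Chern number is therefore $1+q-n=N$.

Applying Lemma~\ref{lem:toric} a total of $b-2$ times, we obtain a good cone
$C$ with $n+b$ facets, whose normals generate $\bZ^{n+1}$, and with $N(C)=N$.
Choose an extremal ray of $C$. Let $p_0$ be the constant that
Theorem~\ref{thm:twist}\eqref{twist2} gives for the corresponding framed knot
and $m=(N,0,\dots,0)$. Choose $p$ with all entries at least $p_0$, large enough
for Lemma~\ref{lem:toric}, and with $|p|$ in the residue class of
Lemma~\ref{lem:toric}\eqref{toric3}. Then the manifolds
\begin{equation}\label{eq:sequence}
Y_{C_p},\quad Y_{C_{p+m}},\quad Y_{C_{p+2m}},\quad\dots
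\end{equation}
are all contactomorphic. Each cone has $n+b+1$ facets. By
\S\ref{ss:cones}\eqref{fact:top}, the common contact manifold $(Y,\xi)$ is
simply connected, with $H_2(Y,\bZ)\cong\bZ^b$ and Chern number $N$.

Transport to $Y$ the torus actions and the invariant Sasakian structures of
\S\ref{ss:cones}\eqref{fact:sasaki}. By Lemma~\ref{lem:toric}\eqref{toric2},
the numbers $D(C_{p+km})$ are pairwise distinct along a subsequence. By
Lemma~\ref{lem:det}, no two of the corresponding tori are conjugate by a
homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
Take the toric singularities with links \eqref{eq:sequence}. The embedding
dimension for a cone $C_{p'}$ is the number of indecomposable elements in its
semigroup of lattice points. Use the coordinates $x_0,\dots,x_n$ of
Lemma~\ref{lem:toric}. There is an integer $j_0$ such that
$(j,1,0,\dots,0)\in C$ for all $j\ge j_0$. This point lies in $C_{p'}$ if
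$j_0\le j\le p_1'$.

Each of these points is indecomposable. In a decomposition into two summands,
one summand has $x_1=\dots=x_n=0$. It lies on the ray that was cut off, so it is
zero. Hence the embedding dimension is at least $p_1'-j_0$, which tends to
infinity along \eqref{eq:sequence}. Normal toric singularities are
Cohen--Macaulay. By Abhyankar's inequality \cite{Ab67}, the multiplicity is
therefore at least the embedding dimension minus $n$.
\end{proof}

\subsection{Constant scalar curvature}

Let $P\subset\bR^2$ be a compact convex polygon, and let $\sigma$ be a measure
on $\partial P$ which is a positive multiple of length on each edge. Put
$S=\sigma(\partial P)/\operatorname{area}(P)$ and
\[
\mathcal L(f)=\int_{\partial P}f\,d\sigma-S\int_Pf\,dx\,dy .
\]
We use the following theorem of Donaldson \cite[Thm.~1]{Do09}. Suppose that
$\mathcal L$ vanishes on affine functions and is positive on all other
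continuous convex functions. Then Abreu's constant scalar curvature equation on
$P$ has a solution with the Guillemin boundary conditions determined by
$\sigma$.

Now let $P$ be the polygon of a symplectic toric orbifold, with labelled edges
given by affine functions $\ell_i$. Define $\sigma$ on the $i$th edge by
$d\ell_i\wedge d\sigma=\pm dx\wedge dy$. Such a solution then defines a
compatible toric K\"ahler metric of constant scalar curvature on the orbifold
\cite{Ab01}.

For the hexagon $P_k$ of \S\ref{ss:hexagons}, the functions $\ell_i$ are the
pairings of $(x,y,1)$ with the six normals. Put $\epsilon=1/k$. Then $\sigma$ is
length on the four edges parallel to the axes, and each of the two remaining
edges has mass $\epsilon^2$. Therefore
\[
S=\frac{10-4\epsilon+2\epsilon^2}{6-\epsilon^2}\le\frac53 .
\]

\begin{lemma}\label{lem:stable}
For $k>20$, the pair $(P_k,\sigma)$ satisfies the hypothesis of Donaldson's
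theorem.
\end{lemma}

\begin{proof}
The polygon and the measure are symmetric about $o=(1,\frac32)$, so
$\mathcal L$ vanishes on affine functions. Let $f$ be convex and not affine.
After subtracting an affine function, we may assume that $f\ge0$ and $f(o)=0$.
Let $\Gamma$ be the union of the four edges parallel to the axes, and put
$I=\int_\Gamma f\,d\sigma$. Divide $P_k$ into six triangles with vertex $o$.

On the triangles over $\Gamma$ we use the standard radial estimate, as in
\cite{ZZ08}. Convexity gives $f(o+t(z-o))\le tf(z)$ for $0\le t\le1$. So the
integral of $f$ over a triangle with base $\beta$ and height $h$ is at most
$\frac h3\int_\beta f\,d\sigma$. Here $h\le\frac32$, so these four triangles
contribute at most $\frac12I$.

Consider next the triangle with vertices $o$, $(\epsilon,0)$ and $(0,\epsilon)$.
Slice it by the lines $x+y=s$ for $\epsilon\le s\le\frac52$. Each slice has
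length at most $\epsilon$ in the coordinate $x$. The line meets $\partial P_k$
at $(0,s)$, and at $(s,0)$ or $(2,s-2)$ according as $s\le2$ or $s\ge2$. On the
slice, $f$ is at most the sum of its values at these two points. As $s$ varies,
they run through disjoint arcs of $\Gamma$ at unit speed. Hence this triangle
contributes at most $\epsilon I$, and by symmetry so does the opposite one.

Altogether $0<\int_{P_k}f\le(\frac12+2\epsilon)I$. Thus $I>0$, and
\[
\mathcal L(f)\ge I-\frac53\Bigl(\frac12+2\epsilon\Bigr)I
=\frac{1-20\epsilon}6\,I>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{main2}]
We keep the notation of \S\ref{ss:hexagons}. The cone with normals
$v_1,\dots,v_4$ is good, since any two adjacent normals form a basis with
$v_0$. The relations among its normals are generated by
$3(v_1+v_3)-2(v_2+v_4)=0$, so its Chern number is $2$.

The manifold $Y_k$ is obtained by blowing up two circle orbits, each with
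weights $(k,k)$. Theorem~\ref{thm:twist}\eqref{twist2}, with $m^1=m^2=(1,1)$,
shows that $Y_k$ is contactomorphic to $Y_{k+1}$ for all large $k$. These
manifolds are simply connected because $v_1,v_2,u$ is a basis.

The vector $v_0$ is positive on the nonzero points of the moment cone. It is
therefore the Reeb vector field of a $T$-invariant contact form on $Y_k$. Its
flow is a circle action. The stabilizer is $\mu_k$ over the two facets with
normals $u$ and $u'$, and is trivial elsewhere. The quotient is the symplectic
toric orbifold with labelled polygon $P_k$.

For $k>20$, Lemma~\ref{lem:stable} and Donaldson's theorem give this orbifold a
compatible toric K\"ahler metric of constant scalar curvature. It lifts to a
$T$-invariant Sasakian structure on $Y_k$ with the given contact form. The two
scalar curvatures differ by a constant \cite[Ch.~7]{BG08}, so the Sasakian
metric also has constant scalar curvature.

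Finally, $|\det(u,v_2,v_3)|=2k-1$ is unbounded. By Lemma~\ref{lem:det}, the
tori lie in infinitely many conjugacy classes.
\end{proof}

\end{document}
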